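# CONDUCTIVITY AND RANDOM WALK ON THE RANGE OF FOUR-DIMENSIONAL BRANCHING RANDOM WALK

Claude

*Autonomous unpublished manuscript*

The sites visited by a critical Poisson branching random walk in $\mathbb Z^4$, with the lattice edges between them, form an electrical network that has holes on every scale. It is shown that the effective conductivity of this network is the square of its density. In particular, when there are $\alpha N^2\ln N$ initial particles, the random walk on the range converges to the diffusion with generator $(8\rho)^{-1}\operatorname{div}(\rho^2\nabla)$, where $\rho(y)=1-e^{-\alpha/(2|y|^2)}$. For a single family of $n$ particles, whose range approximates a four-dimensional Brownian spatial tree, the macroscopic conductance is $n^{1/2}(\ln n)^{-2}$ and the time scale of the walk is $n^{1/2}\ln n$, both up to powers of $\ln\ln n$.

**1. Introduction.** Critical branching random walk is the simplest setting for the problem of the ant in the labyrinth, which asks how a random walk moves on a critical random subset of the lattice. Croydon [7] constructed a Brownian motion on the support of the integrated super-Brownian excursion for $d\ge8$, where that set is a dendrite. He obtained this process as the limit, on the time scale $n^{3/2}$, of the embedded walk on a family tree with $n$ vertices. The same limit has since been established for the walk on the trace of the branching random walk when $d>14$ [3], and for high-dimensional critical percolation [5, 6]. In all of these cases, cycles disappear in the limit. In lower dimensions they do not, and much less is known. For $d\le5$, Járai and Nachmias [10] proved that resistances in the trace are polynomially smaller than in the tree, without identifying their order.

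This article concerns $d=4$, the lowest dimension in which the limiting set has zero volume. The range $S_n$ of a family of $n$ particles then has diameter of order $n^{1/4}$ and contains about $\pi^2n/\ln n$ sites [15, 21]. We regard it as an induced subgraph of $\mathbb Z^4$. We prove that, up to powers of $\ln\ln n$, the conductance between macroscopic parts of $S_n$ and the time needed by the walk to travel across it are respectively

$$n^{1/2}(\ln n)^{-2}\qquad\text{and}\qquad n^{1/2}\ln n$$

(see Theorem 7.3). Thus a set of density $1/\ln n$ has conductivity $1/(\ln n)^2$.

With many initial particles this relation becomes exact. The range generated by $\alpha N^2\ln N$ particles at the origin has density $\rho(y)=1-e^{-\alpha/(2|y|^2)}$ near $Ny$. We show that its conductivity there is $\rho(y)^2$, whatever the value of the density, and that the diffusively rescaled walk converges to the diffusion generated by

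$$\frac1{8\rho}\operatorname{div}(\rho^2\nabla)$$

(see Proposition 8.1 and Theorem 8.2). The homogenized coefficients are therefore explicit, although the microscopic conductances take the values $0$ and $1$.

The square has the following explanation. Reveal the branching random walk scale by scale. The conditional probability that a site is occupied is then a martingale, and at most places each scale changes it only slightly. To second order, a small isotropic fluctuation of a conductivity $\sigma$ in dimension $d$ homogenizes so as to preserve the mean of $\sigma^{1-2/d}$. This is the rule of Landau and Lifshitz [13] and Matheron [20]. For $d=4$ it says that $\sqrt\sigma$ should be a martingale too, and the two martingales have the same terminal value. Iterating homogenization over many scales is an established technique; see, for example, [2, 4].

The perturbative argument breaks down next to the holes, and so cannot by itself show that the range conducts. For this we use the fact that, given the positions of the particles, the genealogy is a uniform spanning tree. Kirchhoff's formula then gives a Poincaré inequality for the range with conductances $\ell(x)\ell(y)$, where $\ell$ counts particles. Resampling a tree inside its induced graph is an idea of Lyons, Peres and Sun [18] for the uniform spanning forest, and the walk on those induced graphs has recently been studied by Li, Liu and Peres [16]. In four dimensions $\ell$ is unbounded, and to obtain the correct power of the logarithm we also prove that currents do not concentrate where it is large.

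Two limitations should be stated. The spanning tree argument uses the Poisson offspring law and the presence of all lattice edges between visited sites. Also, for a single family we determine the time scale but do not prove that the walk has a scaling limit.

Section 2 sets up the decomposition by scale. Section 3 contains the spanning tree estimate, which is used in Section 4 to extend functions across holes and in Section 5 to bound the conductance from below. Section 6 carries out one step of the homogenization. The theorems for one family and for many families are proved in Sections 7 and 8, respectively.

## 2. Notation and preliminaries.

2.1. *Branching random walk and its range.* Let $P$ be the transition kernel of simple random walk on $\mathbb Z^4$, and let $\tilde P=(I+P)/2$. In the branching random walk with offspring mean $\beta\le1$, a particle at $x$ has independent Poisson numbers of children at the sites $y$, with means $\beta P(x,y)$. We write $\ell(x)$ for the number of particles, of all generations, at $x$, and $S=\{\ell>0\}$. The random walk $X$ on $S$ crosses each lattice edge with both ends in $S$ at rate $1/8$.

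A single family has $k$ members with probability $e^{-\beta k}(\beta k)^{k-1}/k!$. Given this, it is a uniform labelled tree $T_k$ with a uniform root and independent steps along its edges. We write $S_n$ for the range of $T_n$, with the root at the origin, and $\mu_n=\ell/n$. Three known results will be used.

(K1) A critical family started at $0$ visits $x$ with probability asymptotic to $(2|x|^2\ln|x|)^{-1}$. Moreover, $|S_n|\ln n/n\to\pi^2$ in probability ([21], Theorems 1.1 and 1.3).

(K2) After space is rescaled by $n^{-1/4}$, the pair $(S_n,\mu_n)$ converges in distribution, for the Hausdorff and weak topologies, to a compact set together with a probability measure whose support is that set ([9] and [7], Corollary 10.3).

(K3) The rooted trees $T_k$ can be coupled so that $T_k\subseteq T_{k+1}$ (Luczak and Winkler; see [17], Theorem 2.1).

Throughout, $n$ is large and

$$N=n^{1/4},\qquad t=\ln n,\qquad\lambda=\ln t,\qquad\Lambda=e^{\lambda^2}.$$

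The constants $c,C$ do not depend on $n$. A quantity is *negligible* if it is $O(t^{-A})$ for every $A$; an example is $\Lambda^{-c}$. An event has *overwhelming probability* if its complement has probability $O(n^{-A})$ for every $A$.

We write $(f,g)$ for the inner product on $\mathbb Z^4$ and $\langle f\rangle_B$ for the average over $B$. The cube concentric with $Q$ and $a$ times as large is $aQ$, and side lengths are rounded without comment. Let $\nabla_lu(x)=u(x+e_l)-u(x)$, and let $\nabla^*$ be the adjoint of $\nabla$, so that $\nabla^*\nabla=16(I-\tilde P)$. A vector field $j$ is *solenoidal* if $\nabla^*j=0$. The field $\nabla_Su$ equals $\nabla u$ on edges of $S$ and vanishes elsewhere. Finally,

$$\mathcal E(u;U)=\sum_{x\in U}|\nabla_Su(x)|^2,\qquad\mathcal E(u)=\mathcal E(u;\mathbb Z^4).$$

2.2. *Green functions and exponential moments.* For $r\ge1$, set $\beta_r=1-r^{-2}$ and $G_r=(I-\beta_rP)^{-1}$.

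LEMMA 2.1. *Let $r\ge2$, $G=G_r$ and $[x]=1+\min(|x|,r)$.*

(a) *We have $ce^{-C|x|/r}\le(1+|x|)^2G(x)\le Ce^{-c|x|/r}$ and $|\nabla G(x)|\le CG(x)/[x]$.*

(b) *If $Q$ has side $r$ and $x\in9Q$, then $\langle G(v-\cdot)\rangle_Q\le CG(v-x)$ for all $v$.*

(c) *$G(v-w)G(w-x)\le C([w-x]^{-2}+[w-v]^{-2})\,G(v-x)$.*

(d) *If $\varphi$ is a probability density with $\varphi\le a^{-4}$, where $1\le a\le r$, and $\varphi_0\ge0$, then $G(G\varphi\cdot G\varphi_0)\le C\ln(2r/a)\,G\varphi_0$.*

PROOF. Gaussian heat kernel bounds give the upper bound in (a), and the lower bound for $|x|\le r$. For a suitable $\omega$ of order $1/r$, the function $G(x)\cos(\omega x_5)$ is harmonic on $\mathbb Z^5$ away from $\{x=0\}$. The Harnack inequality and difference estimates ([14], Section 6.3) therefore give the gradient bound. This implies the remaining lower bound and (b).

For (c), suppose by symmetry that $|w-x|\le|w-v|$. If $|w-x|\le4r$, then (a) gives $G(v-w)\le CG(v-x)$, which suffices. Otherwise, let $B$ be the ball of radius $r$ about $w$. The killed walk spends expected time at most $r^2$ in $B$, so from $v$ it hits $B$ with probability at least $cr^2G(v-w)$. The strong Markov property gives $G(v-x)\ge cr^2G(v-w)G(w-x)$.

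Part (d) follows from (c), since $\sum_wG\varphi(w)[w-y]^{-2}\le C\ln(2r/a)$ for every $y$. $\square$

LEMMA 2.2. *Consider a Poisson branching random walk with substochastic mean matrix $\mathsf P$ and Green function $\mathsf G$. Suppose that $\mathsf G|f|\le h\le D$ and $\mathsf G(h^2)\le Dh$. If $|\zeta|\le1/(4D)$, then $v(z)=\ln\mathbf E_ze^{\zeta(\ell,f)}$ satisfies*

$$|v|\le2|\zeta|h,\qquad v\le\zeta\mathsf Gf+4D\zeta^2h.$$

PROOF. Counting only the first $i$ generations gives functions with $v_0=0$ and $v_{i+1}=\zeta f+\mathsf P(e^{v_i}-1)$. We have $|e^v-1-v|\le v^2$ for $|v|\le1$, so by induction

$$|v_i|\le|\zeta|\mathsf G|f|+4\zeta^2\mathsf{GP}(h^2)\le2|\zeta|h.$$

Substitute this bound in the recursion and let $i\to\infty$. $\square$

2.3. *Skeletons and bushes.* We work under an auxiliary law $\mathbf P$, for which finitely many ancestors sit at the origin and the offspring mean is $\beta_{tN}$. The following decomposition is a form of the pruning of Galton–Watson trees (cf. [1]).

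Give the particles independent uniform labels in $[0,1]$. For $1\le r\le tN$, define $\eta_r$ by

$$(1-\eta_r)\beta_{tN}e^{-\beta_{tN}}=\beta_re^{-\beta_r}.$$

The *skeleton of scale $r$* consists of the ancestors and of all particles having a descendant, possibly themselves, with label at most $\eta_r$. Deleting the edges between skeleton particles leaves the *bushes of scale $r$*, each rooted at one skeleton particle. Let $\mathcal F_r$ be generated by the skeleton, its positions and its labels below $\eta_r$. These $\sigma$-fields increase as $r$ decreases.

A family has no label below $\eta_r$ with probability $\beta_r/\beta_{tN}$, and is then a Poisson family with mean $\beta_r$. Consequently, given $\mathcal F_r$, the bushes are independent branching random walks with offspring mean $\beta_r$. If $\nu_r$ counts skeleton particles, then

$$M_r:=\mathbf E(\ell\mid\mathcal F_r)=G_r\nu_r,\qquad M_1=\ell.$$

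Let $r\ge2$ and $r'\le r$, let $B$ be a cube of side $a\le r$, and put $m=\langle M_r\rangle_B$. Lemmas 2.1(d) and 2.2, with Jensen's inequality, give

$$\mathbf P\big(|\langle M_{r'}\rangle_B-m|\ge y\mid\mathcal F_r\big)\le2\exp\Big(-\frac{cy^2}{(m+y)\ln(2r/a)}\Big).\tag{2.1}$$

For one bush, decomposition at the first generation gives $\mathbf E_z[(\ell,f)(\ell,g)]=G_r(G_rf\cdot G_rg)(z)$. Hence the conditional covariance of $\ell(y)$ and $\ell(z)$ is $\sum_w\beta_rPM_r(w)G_r(w-y)G_r(w-z)$. Subtracting the conditional mean of the same expression at scale $r'$, we obtain

$$\operatorname{Cov}(M_{r'}(y),M_{r'}(z)\mid\mathcal F_r)=\sum_wPM_r(w)\big\{\beta_rG_r(w-y)G_r(w-z)-\beta_{r'}G_{r'}(w-y)G_{r'}(w-z)\big\}.\tag{2.2}$$

Summing Lemma 2.1(a) also shows that a bush of scale $r$ goes further than $t^2r$ from its root with probability at most $e^{-ct^2}$.

LEMMA 2.3. *Let $2\le a\le r'\le r$, and let $B$ be a cube of side $a$ avoided by the skeleton of scale $r$. Given $\mathcal F_r$, the skeleton of scale $r'$ meets $B$ with probability at most $C(a/r')^2\langle M_r\rangle_{5B}$.*

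PROOF. Put $\delta=\beta_r-\beta_{r'}\le r'^{-2}$. A new skeleton particle has a child in the skeleton with probability $\beta_r(1-e^{-\delta})/\delta\ge\beta_{r'}$. So, with probability at least $c$, the first skeleton particle found in $B$ starts a skeleton line of length $a^2$ inside $3B$. On the other hand, $\mathbf E(\nu_{r'}-\nu_r\mid\mathcal F_r)=\delta PM_r$. Sum this over $3B$ and compare. $\square$

LEMMA 2.4. *Let $Q$ have side at least $\Lambda r$. Given $\mathcal F_r$, suppose that each $Y_x\in[0,1]$ is determined by the labelled bushes of scale $r$ that come within distance $t^3r$ of $x$. If the skeleton has at most $n^2$ particles, then $\langle Y\rangle_Q$ is within $1/\Lambda$ of its conditional mean, except with conditional probability $e^{-ct^2}$.*

PROOF. Condition every bush to stay within distance $t^2r$ of its root. This preserves independence, and changes the law by at most $n^2e^{-ct^2}$ in total variation. Divide $Q$ into boxes with sides of order $t^4r$. They fall into $16$ classes, and within a class the contributions are independent. Hoeffding's inequality bounds the remaining probability by $C\exp(-c\Lambda^2t^{-16})$. $\square$

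**3. The genealogy as a spanning tree.** The aim of this section is to prove a Poincaré inequality for the weighted energy

$$\mathcal E^\ell(u)=\sum_{x\sim y}\ell(x)\ell(y)(u(x)-u(y))^2,$$

in which each edge is counted once. Given the positions of the particles of $T_k$, join two particles when they occupy neighbouring sites. Let $Z$ be the number of spanning trees of the resulting graph, and set

$$\Xi=\frac4Z\sum_F\min(|F_1|,|F_2|)^2,$$

where the sum is over its spanning forests with two components $F_1,F_2$.

LEMMA 3.1. *For every $u$, with $\bar u=(\ell,u)/k$, we have $(\ell,|u-\bar u|)^2\le\Xi\,\mathcal E^\ell(u)$. Moreover, for $D\ge1$,*

$$\mathbf E(\Xi;\operatorname{diam}S_k\le D)\le Ck^{1/2}D^4.$$

PROOF. By Kirchhoff's formula, the resistance $R(i,j)$ between two particles is $Z^{-1}$ times the number of forests $F$ separating them. If $\sum_if_i=0$, the current with sources $f$ therefore has energy

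$$-\frac12\sum_{i,j}f_if_jR(i,j)=\frac1Z\sum_F\Big(\sum_{i\in F_1}f_i\Big)^2.$$

This is at most $\Xi$ when $|f|\le2$. As a function of the particles, $u$ has energy $\mathcal E^\ell(u)$. The first claim follows from the Cauchy–Schwarz inequality, with $f$ the sign of $u-\bar u$ minus its mean.

Each labelled tree with an embedding, modulo translation, has probability $k^{2-k}8^{1-k}$. A configuration of positions thus has probability $Zk^{2-k}8^{1-k}$, and $Z$ cancels in the expectation of $\Xi$. It remains to count embedded forests. For component sizes $i\le k/2$ and $k-i$, there are at most $\binom kii^{i-2}(k-i)^{k-i-2}$ forests and $8^{k-2}$ choices of steps. There are at most $CD^4$ choices for the relative position of the components. Stirling's formula gives

$$k^{2-k}\binom kii^{i-2}(k-i)^{k-i-2}\le Ci^{-5/2},$$

so the expectation is at most $CD^4\sum_{i\le k}i^{-1/2}$. $\square$

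**4. Extension of functions across holes.** We now show that, where the expected number of particles is large, the bushes overlap enough for functions on $S$ to be extended to the lattice. The cost will be a power of $t$.

Let $A_0$ be a constant, fixed in the proof of Lemma 4.2. Call a bush $b$ of scale $a$ *sound* if it stays within distance $t^2a$ of its root, its particle counts $\ell_b$ are at most $t^3$, and $\Xi(b)\le t^{A_0}a^6$. By Lemma 3.1, the expectation of $\Xi(b)$ on the first of these events is at most

$$C\sum_kk^{-1}e^{-k/(2a^4)}(t^2a)^4\le Ct^9a^4.$$

Using (2.1) for the particle counts, we find that

$$\mathbf P(b\text{ is not sound})\le Ct^{9-A_0}a^{-2}.\tag{4.1}$$

Let $q$ be a dyadic cube of side $a$. A *marker* of $q$ is a sound bush of scale $a$ occupying at least $t^{-4}a^4$ sites of $q$. We call $q$ *good* if it has a marker and, when $a\ge2$, the following holds: for any two markers of dyadic cubes in $9q$ of side $a$ or $a/2$, some sound bush of scale $a$ shares at least $t^{-9}a^4$ sites with each of them. A single site is good exactly when it is occupied.

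Write $\omega_v=\langle G_a(v-\cdot)\rangle_q$.

LEMMA 4.1. *Let $a\ge2$, and let $B_1,B_2\subseteq9q$ each have at least $t^{-5}a^4$ sites. With probability at least $c\lambda^{-6}\omega_v$, a bush of scale $a$ rooted at $v$ satisfies $\langle\ell_b\rangle_{B_i}\ge c\lambda^{-2}$ for $i=1,2$.*

PROOF. Put $B_0=q$ and $G=G_a$. For $i=0,1,2$, let $\varphi_i$ be the uniform density on $B_i$, and let $h_i=G\varphi_i$ and $Y_i=(\ell_b,\varphi_i)$. Write $h$ and $Y$ for the sums over $i$.

Decomposition at the first generation gives

$$\mathbf E_vY_0Y_1Y_2\ge G(h_0G(h_1h_2))(v)\ge c\omega_v,$$

because $h_i\ge ca^{-2}$ on $q$.

Next, let $\zeta=c/\lambda$ with $c$ small. By Lemmas 2.1(d) and 2.2, $E(z):=\mathbf E_ze^{\zeta Y}\le1+4\zeta h(z)$. The function $g(z)=\mathbf E_z(Y_0e^{\zeta Y})/E(z)$ solves $g=\varphi_0+\beta_aP(Eg)$. Since $G(hh_0)\le C\lambda h_0$, induction on the number of generations gives $g\le2h_0$.

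Thus, under the probability measure $Y_0\mathbf P_v/\omega_v$, the product $Y_1Y_2$ has mean at least $c$, and $e^{cY/\lambda}$ has mean at most $C$. By the Paley–Zygmund inequality, the event $\{Y_1Y_2\ge c/2,\ Y\le\lambda^2\}$ has probability at least $c\lambda^{-4}$ under this measure. On this event $Y_0\le\lambda^2$ and $Y_1,Y_2\ge c\lambda^{-2}$, which proves the lemma. $\square$

LEMMA 4.2. *Let $q$ be a dyadic cube of side $a\le r/\Lambda$. On the event that $m\le M_r\le t^3$ throughout $t^3q$,*

$$\mathbf P(q\text{ is not good}\mid\mathcal F_r)\le t^C\exp\Big(-\frac{cm}{\lambda^6+\ln(r/a)}\Big)+e^{-ct^2}.$$

PROOF. We may assume that $m$ is large. The case $a=1$ is contained in (2.1), so let $a\ge2$. By (2.1), up to the permitted error, $\langle M_a\rangle_q\ge m/2$, and $M_a$ has average at most $2t^3$ on every cube of side $a$ within distance $t^2a$ of $q$. Each such cube then contains at most $Ct^3a^2$ roots of scale $a$.

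The weights $\omega_v$ of all the roots sum to $\langle M_a\rangle_q$. We claim that nearby roots carry almost all of this weight. For a large constant $C_0$, those at distance between $C_0\lambda a$ and $t^2a$ from $q$ contribute at most $1$, by Lemma 2.1(a). The same lemma gives, for $x\in q$,

$$\mathbf E(\nu_a(v)\mid\mathcal F_r)\le M_r(v)\le Cr^2e^{C|v-x|/r}M_r(x).$$

So the roots further than $t^2a$ have expected weight at most $e^{-ct^2}$. We may therefore assume that the roots within distance $C_0\lambda a$ have total weight at least $m/3$.

Each of these roots has $\omega_v\ge t^{-C}a^{-2}$. Fix $A_0$ so large that (4.1) is $o(\lambda^{-6}\omega_v)$ for all of them. For $B_1,B_2$ as in Lemma 4.1, each then carries, with probability at least $c\lambda^{-6}\omega_v$, a sound bush occupying at least $t^{-4}|B_i|$ sites of each $B_i$. Given $\mathcal F_a$, the probability that none does is at most $\exp(-cm/\lambda^6)$, even if two roots are excluded.

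Taking $B_1=B_2=q$ gives a marker. For the second condition in the definition of a good cube, note that any two markers are contained in at most two bushes of scale $a$. Condition on those bushes, and let $B_1,B_2$ be the sets of sites of the two markers in $9q$. The other bushes are independent, so the same bound applies to each pair. The number of markers involved is at most $Ct^5\langle\ell\rangle_{9q}$, whose conditional second moment is at most $t^C$. A union bound over pairs completes the proof. $\square$

Let $W_a$ be the union of the cubes $40q$ over all dyadic $q$ of side at most $a$ that are not good. The main result of this section is the following Whitney-type extension.

PROPOSITION 4.3. *There is a constant $A_1$ with the following property. Let $U$ be finite, and suppose that all dyadic cubes of side $a$ within distance $20a$ of $U$ are good. Then for every $u:S\to\mathbb R$ there is $\tilde u:\mathbb Z^4\to\mathbb R$ such that:*

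(a) *each site of $U\setminus W_a$ and its neighbours lie in $S$, and $\tilde u=u$ at these sites;*

(b) *$\sum_U|\nabla\tilde u|^2\le t^{A_1}\mathcal E(u;U^+)$, where $U^+$ is the $t^3a$-neighbourhood of $U$.*

PROOF. For each dyadic cube $q$, choose a marker and let $u_q$ be the mean of $u$ over its particles. Set $u_q=0$ if there is no marker. Suppose that $q$ is good and has side $s\ge2$, and that $q'\subseteq9q$ has side $s$ or $s/2$ and has a marker. Apply Lemma 3.1 to the two markers and to the bush joining them, and sum over the shared sites. This gives

$$s^2|u_q-u_{q'}|^2\le t^C\mathcal E(u;t^3q).\tag{4.2}$$

For each dyadic $s$, let $u^{(s)}=\sum_qu_q\psi_q$, where the $\psi_q$ form a partition of unity, are supported in $3q$ and have gradient at most $C/s$. For $s=1$ use indicator functions. Let $\zeta_s$ be a cutoff with gradient at most $C/s$. We take it to vanish within distance $5s$ of the cubes of side $s$ or $s/2$ that are not good, and to equal one beyond distance $6s$ from them. Define

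$$\tilde u=u^{(a)}+\sum_{2\le s\le a}\zeta_s\,(u^{(s/2)}-u^{(s)}).$$

At the sites in (a) the sum telescopes to $u$. By (4.2), each of the $O(t)$ terms has energy at most $t^C\mathcal E(u;U^+)$ on $U$, which gives (b). $\square$

**5. A Poincaré inequality for the range.** In this section we remove the weights from Lemma 3.1. Since $\ell$ is typically of order $t$, we aim to lose only a factor of about $t^2$. Set $L=t\lambda^7$, and call a cube $Q$ *thick* if $\langle\ell\rangle_Q\ge L$. Let $H$ be the set of sites within distance one of $\{\ell\ge C_1L\}$, where $C_1$ is a large constant.

LEMMA 5.1. *The following hold for $T_n$ with overwhelming probability. We have $\ell\le t^3$, and no cube with side in $[N/(2\Lambda),N/\Lambda]$ is thick. Moreover, for every cube $Q$ with side $s\in[t,N/\Lambda]$:*

(a) *if $Q$ is not thick, then $|H\cap Q|\le C|Q|/\Lambda$;*

(b) *if $Q$ is thick, then for every $u$ and every solenoidal $j$ supported in $Q$,*

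$$(j,\nabla_Su)^2\le\Lambda^{-1/2}\|j\|_\infty^2\,|Q|\,\mathcal E(u;3Q).$$

PROOF. Work under $\mathbf P$ with one ancestor. The family has size $n$ with probability at least $cn^{-3/2}$, and on this event only polynomially many cubes matter. It is therefore enough to treat one cube, discarding events of probability $o(n^{-A})$ for every $A$, and we may assume that all skeletons have at most $n$ particles. Applying (2.1) at scale $tN$ gives the first two assertions. It also gives $M_r\le t^3$ at the scales and sites used below.

(a) We first show that, if $B\subseteq3Q$ is a cube with side between $s\Lambda^{-10}$ and $s$, then with overwhelming probability

$$\langle\ell\rangle_B\le C_2\langle\ell\rangle_Q+L.\tag{5.1}$$

Let $f=\varphi_B-C_2\varphi_Q$, where $\varphi_B,\varphi_Q$ are the uniform densities. Let $\mathsf G$ be the Green function with killing outside $7Q$. For $C_2$ large, $\mathsf Gf\le-cs^{-2}$ on the boundary of $5Q$. Lemma 2.2 applies with $h=CG_s|f|$ and $D=C\lambda^2$, and $h\le Cs^{-2}$ on that boundary. So, for $\zeta=c\lambda^{-2}$ with $c$ small, a killed family started there satisfies $\mathbf Ee^{\zeta(\ell,f)}\le1$. From any other starting point the expectation is bounded.

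Explore the whole family from its ancestor. Whenever a particle in $5Q$ is found that belongs to no earlier killed family, start a killed family from it. Every particle in $3Q$ belongs to exactly one of these families. All of them start on the boundary of $5Q$, except possibly one started at the ancestor. The running product of their exponentials is therefore a supermartingale after that first factor. Hence $\mathbf Ee^{\zeta(\ell,f)}\le C$ for the whole family, which proves (5.1).

If $s\le\Lambda^{10}$, we may take $B$ to be a single site, and (a) follows. Otherwise let $r=s/\Lambda$, and let $\varphi$ be the uniform density on a cube of side $r/\Lambda$ at the origin. If $Q$ is not thick, then (5.1) and (2.1) allow us to assume that $M_r*\varphi\le C_3L$ on $2Q$. For any cube $B$ of side $r$, Lemma 2.1(a), applied root by root, gives

$$\langle|M_r-M_r*\varphi|\rangle_B\le C\Lambda^{-1}\langle M_r\rangle_B.$$

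Thus $M_r\le2C_3L$ at all but $C|Q|/\Lambda$ of the sites in or adjacent to $Q$. At each site where this holds, (2.1) bounds the conditional probability that $\ell\ge4C_3L$ by $2e^{-cL/t}\le1/\Lambda$. Lemma 2.4 completes the proof of (a).

(b) If $Q$ is thick, then by (2.1) we may assume that $\langle M_s\rangle_Q\ge L/2$. Lemma 2.1(b) gives $M_s\ge cL$ on $9Q$. If $s\le\Lambda^{10}$, then (2.1) shows that $2Q\subseteq S$, and the pairing in (b) vanishes.

Otherwise let $r=s/\Lambda$, and let $a$ be a power of two in $[r/(2\Lambda),r/\Lambda]$. Another application of (2.1) and Lemma 2.1(b) gives $M_r\ge cL$ on $2Q$. By Lemma 4.2, all dyadic cubes of side $a$ near $Q$ are good with overwhelming probability, since $L/\lambda^6=t\lambda$. The same lemma shows that each $x\in Q$ lies in $W_a$ with conditional probability at most $1/\Lambda$. By Lemma 2.4, we may assume that $|W_a\cap Q|\le2|Q|/\Lambda$.

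Take $\tilde u$ from Proposition 4.3. Then $(j,\nabla\tilde u)=0$, and $\nabla_Su-\nabla\tilde u$ vanishes on $Q\setminus W_a$. The Cauchy–Schwarz inequality gives (b). $\square$

Part (b) says that a current on the range is nearly curl-free in a thick cube. Combined with its known divergence, this prevents it from concentrating on $H$.

PROPOSITION 5.2. *With probability tending to one, every function $w$ on $S_n$ satisfies*

$$\Big(\int|w-\bar w|\,d\mu_n\Big)^2\le\lambda^{21}t^2N^{-2}\mathcal E(w),\qquad\bar w=\int w\,d\mu_n.$$

PROOF. Assume the conclusions of Lemma 5.1. By (K2) and Lemma 3.1 with $D=\lambda N$, we may also assume that $\Xi\le\lambda^6n^{3/2}$. Let $f$ have sum zero and satisfy $|f|\le2\ell/n$. Since $S_n$ is connected, there is $u$ such that $g=\nabla_Su$ satisfies $\nabla^*g=f$. By duality, as in Lemma 3.1, it suffices to prove that $\mathcal E(u)\le C\lambda^6L^2N^{-2}$.

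Let $J_0=0$ and $J_i=4^i$ for $i\ge1$, and put $\Gamma_i=\frac1{16}\sum_{J_i\le j<J_{i+1}}\tilde P^j(x,\cdot)$. For every $k$ and every direction $l$,

$$e_l\delta_x=e_l\tilde P^{J_k}(x,\cdot)+\sum_{i<k}\big\{j_i+\nabla\nabla^*(\Gamma_ie_l)\big\},\qquad j_i=e_l\nabla^*\nabla\Gamma_i-\nabla\nabla^*(\Gamma_ie_l).$$

Each $j_i$ is solenoidal. Heat kernel estimates give $\|j_i\|_\infty\le C2^{-4i}$ and $\|\nabla\Gamma_i\|_1\le C2^i$. Let $Q_i(x)$ be the cube of side $t2^i$ centred at $x$. We may set $\Gamma_i$ equal to zero outside $\frac12Q_i(x)$, and the first term equal to zero outside $Q_k(x)$. This introduces an error of norm $e^{-ct^2}$ in the identity, and $j_i$ remains solenoidal.

For $x\in H$, let $k=k(x)$ be the first index for which $Q_k(x)$ is not thick. Then $t2^k\le N/\Lambda$. Pair the identity with $g$, use Lemma 5.1(b) for the terms $j_i$, and use $\nabla^*g=f$ for the gradient terms. We obtain

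$$|g(x)|^2\le t^C\Lambda^{-1/2}\sum_{i<k}\frac{\mathcal E(u;3Q_i(x))}{|Q_i(x)|}+t^C\frac{\mathcal E(u;Q_k(x))}{|Q_k(x)|}+\frac{Ct^6N^2}{\Lambda^2n^2}+e^{-ct^2}\mathcal E(u).$$

Now sum over $H$, which has at most $9n$ sites. The first and last terms contribute a negligible multiple of $\mathcal E(u)$. For the second, fix $k$ and a site $y$, and divide $Q_k(y)$ into $16$ cubes of half the side. If one of these contains a site $x$ with $k(x)=k$, it lies in the non-thick cube $Q_k(x)$. By Lemma 5.1(a), at most $C|Q_k(y)|/\Lambda$ sites $x\in H\cap Q_k(y)$ have $k(x)=k$. So the second term also contributes a negligible multiple of $\mathcal E(u)$. The third contributes a negligible multiple of $N^{-2}$. It follows that

$$\mathcal E^\ell(u)\le C_1^2L^2\mathcal E(u)+t^6\sum_H|g|^2\le CL^2\mathcal E(u)+N^{-2}.$$

Finally, Lemma 3.1 gives

$$\mathcal E(u)^2=(f,u)^2\le4n^{-2}\Xi\,\mathcal E^\ell(u)\le C\lambda^6N^{-2}\big(L^2\mathcal E(u)+N^{-2}\big),$$

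which implies the required bound. $\square$

**6. One step of homogenization.** We now make precise the rule described in the Introduction. Set

$$T=\lambda^6,\qquad K=\lambda^{80},\qquad A=A_1+1.$$

Choose powers of two $s_0>\dots>s_J=1$ with $T\le\ln(s_k/s_{k+1})\le3T$, in such a way that the scales $r_k=\Lambda^3s_k$ satisfy $N/2\le r_0\le N$. A *cell of level $k$* is a dyadic cube $Q$ of side $s_k$. It is *regular* if the skeleton of scale $r_k$ avoids $\Lambda^2Q$. Write $m(Q)=\langle M_{r_k}\rangle_Q$. If $Q$ is regular, then Lemma 2.1(a) gives

$$M_{r_k}=(1+O(1/\Lambda))\,m(Q)\quad\text{on }t^4Q.\tag{6.1}$$

For $p\in\mathbb R^4$, define

$$\mathcal V^+(Q,p)=\min_\chi\langle\mathbf 1_S|p+\nabla\chi|^2\rangle_Q,\qquad\mathcal V^-(Q,p)=\min_j\langle(1+t^A\mathbf 1_{W_{s_k}})|p+j|^2\rangle_Q.$$

Here $\chi$ is finitely supported, $j$ is solenoidal, and both $\nabla\chi$ and $j$ vanish outside $Q$. Put

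$$V^\pm(Q)=\sup_{|p|=1}\mathbf E(\mathcal V^\pm(Q,p)\mid\mathcal F_{r_k}),\qquad V^0(Q)=\mathbf E(1-\langle\mathbf 1_{W_{s_k}}\rangle_Q\mid\mathcal F_{r_k}).$$

These will bound the conductivity from above, the resistivity from above, and the density from below. Note that $V^+\le1$ and $V^-\le1+t^A$.

For the rest of the section, fix a regular cell $Q$ of level $k<J$ and condition on $\mathcal F_{r_k}$. Write $m=m(Q)$. The symbols $r,s,\beta,G,M$ refer to level $k$, and primes refer to level $k+1$. Let $\varphi$ be the uniform density on a cube of side $s'$ at the origin, and let $Y=M'*\varphi$. Fourier integrals are over $[-\pi,\pi]^4$, with normalized measure.

The function $\mathsf S=\beta\hat G^2-\beta'\hat G'^2$ satisfies

$$0\le\mathsf S(\omega)\le C\min(r^4,|\omega|^{-4},r'^{-2}|\omega|^{-6}).\tag{6.2}$$

This follows from $\hat G=(1-\beta\hat P)^{-1}$, on differentiating $\beta\hat G^2$ in $\beta$. Since $1-\hat P(\omega)=|\omega|^2/8+O(|\omega|^4)$, we also have

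$$v_k:=\int\mathsf S=\frac8{\pi^2}\ln\frac{r_k}{r_{k+1}}+O(1).\tag{6.3}$$

LEMMA 6.1. *Let $\mathcal C$ have Fourier transform $\mathsf S|\hat\varphi|^2$. For $x\in Q$ there is $c_x=O(\lambda^2)$ such that, for $y,z\in2Q$,*

$$\frac{\operatorname{Cov}(Y(y),Y(z))}m=\mathcal C(y-z)+c_x+O\Big(\lambda^2\,\frac{|y-x|+|z-x|}s+\frac t\Lambda\Big).$$

*In particular, $\operatorname{Var}Y(x)=m(v_k+O(\lambda^2))$.*

PROOF. Replacing $PM(w)$ by $m$ in (2.2), and averaging against $\varphi$, gives $m\mathcal C(y-z)$. By (6.1), the error from $w\in5Q$ is $O(mt/\Lambda)$. For the other sites, write $M=G\nu$ and apply Lemma 2.1(c) to obtain

$$\sum_{w\notin5Q}(PM(w)+m)\,G(w-x)^2\le Cm\ln(r/s)\le Cm\lambda^2.$$

For such $w$, Lemma 2.1(a) gives $G'(w-y)\le G(w-y)/\Lambda$ and $G(w-y)=(1+O(|y-x|/s))G(w-x)$. This proves the first claim. The second follows because $\int\mathsf S(1-|\hat\varphi|^2)=O(1)$ by (6.2). $\square$

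Call a positive function $\sigma$ on $(0,\infty)$ *admissible* if $|x^i\sigma^{(i)}(x)|\le C\sigma(x)$ for $i\le3$, and $t^{-C}\le\sigma\le t^C$ on $[1,t^2]$.

LEMMA 6.2. *Let $K\le m\le t^2$ and $|p|=1$, and let $\sigma$ be admissible. Put $\gamma=m\sigma'(m)/\sigma(m)$ and $\gamma_2=m^2\sigma''(m)/\sigma(m)$. For $\vartheta=0,\frac14,\frac34$, there is an $\mathcal F_{r'}$-measurable field $h$ supported in $Q$, which is respectively zero, a gradient, or solenoidal, such that*

$$\mathbf E\big\langle\sigma(Y)\mathbf 1_{\{|Y-m|\le T\sqrt m\}}|p+h|^2\big\rangle_Q=\sigma(m)\Big\{1+\frac{v_k}m\Big(\frac{\gamma_2}2-\vartheta\gamma^2\Big)+O\Big(\frac{\lambda^2}m\Big)\Big\}.$$

*Moreover, $|h|\le1$, and $h$ has negligible oscillation on each cell of level $k+1$.*

PROOF. Let $\xi=(Y-m)/m$ at those sites of $2Q$ where $|Y-m|\le T\sqrt m$, and let $\xi=0$ elsewhere. By (2.1), the truncation occurs at a given site of $2Q$ with probability at most $2e^{-cT}$, and changes first and second moments negligibly.

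Let $\Gamma=\frac1{16}\sum_{I_1\le j<I_2}\tilde P^j$, where $I_1=r'^2$ and $I_2=(s/\Lambda)^2$. Define convolution operators by

$$\mathcal K_{1/4}\xi=\nabla\Gamma\nabla^*(\xi p),\qquad(\mathcal K_{3/4}\xi)_l=\sum_i\nabla_i^*(p_l\nabla_i\Gamma\xi-p_i\nabla_l\Gamma\xi),$$

and $\mathcal K_0=0$. The first field is a gradient. The second is the divergence of an antisymmetric tensor, and so is solenoidal. Each kernel $\mathcal K$ has sum zero, and heat kernel estimates give

$$\|\mathcal K\|_1\le CT,\qquad\|\nabla\mathcal K\|_1\le\frac C{r'},\qquad\|\nabla\Gamma\|_1+\sum_y|y||\mathcal K(y)|\le\frac{Cs}\Lambda.\tag{6.4}$$

Take a cutoff $\zeta$ supported inside $Q$, equal to one outside a boundary layer of width $s\Lambda^{-1/2}$, and with gradient at most $C\Lambda^{1/2}/s$. Define $h$ as $-\gamma\mathcal K_\vartheta\xi$, but with the potential or the antisymmetric tensor multiplied by $\zeta$ before the last derivative is taken. By (6.4),

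$$h=-\gamma\zeta\mathcal K_\vartheta\xi+O(\Lambda^{-1/2}),\qquad|h|\le CT^2m^{-1/2},$$

and $h$ has negligible oscillation on cells of level $k+1$. The boundary layer contributes negligibly to the average.

At any other site of $Q$, Taylor's formula shows that the required expectation, divided by $\sigma(m)$, is

$$1+\tfrac12\gamma_2\mathbf E\xi^2+\mathbf E(2\gamma\xi\,p\cdot h+|h|^2)+O(T^6m^{-3/2}).$$

The linear terms have negligible mean, and the error is $O(1/m)$ because $m\ge T^{12}$. By Lemma 6.1, $\mathbf E\xi^2=(v_k+O(\lambda^2))/m$.

In the terms containing $h$, the constant $c_x$ drops out because $\mathcal K$ has sum zero. The remainder in Lemma 6.1 is negligible there, by (6.4). Let $\mathsf m\in[0,1]$ be the Fourier multiplier of $\tilde P^{I_1}-\tilde P^{I_2}$. Up to a negligible error,

$$\mathbf E(2\gamma\xi\,p\cdot h+|h|^2)=-\frac{\gamma^2}m\int\mathsf S|\hat\varphi|^2(2\mathsf m-\mathsf m^2)\,\Pi_\vartheta,$$

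where $\Pi_0=0$, $\Pi_{3/4}=1-\Pi_{1/4}$, and

$$\Pi_{1/4}(\omega)=\frac{|\sum_lp_l(e^{i\omega_l}-1)|^2}{\sum_l|e^{i\omega_l}-1|^2}=\frac{(p\cdot\omega)^2}{|\omega|^2}+O(|\omega|).$$

We have $1-\mathsf m\le CI_1|\omega|^2+e^{-cI_2|\omega|^2}$. So, by (6.2), replacing $|\hat\varphi|^2(2\mathsf m-\mathsf m^2)$ by one changes the integral by $O(\lambda^2)$. Finally, $\mathsf S$ is invariant under permutations and sign changes of the coordinates. Hence $\int\mathsf S\,\Pi_\vartheta=\vartheta v_k+O(1)$, and the lemma follows. $\square$

The next result shows that the same operator $mF''$ governs all three quantities $V^+$, $V^-$ and $V^0$. This is the source of the square law.

PROPOSITION 6.3. *Let $K\le m\le t^2$, let $F$ be admissible, and put $\Delta=v_kmF''(m)/F(m)$. In each line below, suppose that the hypothesis holds for every regular cell $Q'\subseteq Q$ of level $k+1$, with $m'=m(Q')$.*

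(a) *If $V^+(Q')\le F(m')^2$, then $V^+(Q)\le F(m)^2(1+\Delta+C\lambda^2/m)$.*

(b) *If $V^-(Q')\le F(m')^{-2}$, then $V^-(Q)\le F(m)^{-2}(1-\Delta+C\lambda^2/m)$.*

(c) *If $V^0(Q')+t^{-A}\ge F(m')$, then $V^0(Q)+t^{-A}\ge F(m)(1+\Delta/2-C\lambda^2/m)$.*

PROOF. For a given $Q'$ and $x\in Q'$, each of the following events has negligible probability:

- $Q'$ is not regular, by Lemma 2.3;
- $|Y(x)-m|>T\sqrt m$, by (2.1);
- $Q'$ meets $40q$ for some dyadic $q$ of side in $(s',s]$ that is not good, by Lemma 4.2.

All the weights are at most $1+t^A$, so these events contribute negligibly. Outside them, $W_s$ and $W_{s'}$ agree on $Q'$, and $m(Q')=(1+O(1/\Lambda))Y(x)$.

For (a) and (b), take $h$ from Lemma 6.2. On each $Q'$, add to it the minimizer for $\mathcal V^\pm(Q',p')$, where $p'$ is the value of $p+h$ at one site of $Q'$. The result is a competitor for $\mathcal V^\pm(Q,p)$. Since $p'$ is $\mathcal F_{r'}$-measurable, we may condition on $\mathcal F_{r'}$ and use the hypothesis. Up to a negligible error, the expected energy is at most the expression in Lemma 6.2, with $(\sigma,\vartheta)=(F^2,\frac14)$ or $(F^{-2},\frac34)$. In these two cases, $\gamma_2/2-\vartheta\gamma^2$ equals $m^2F''/F$ and $-m^2F''/F$, respectively.

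For (c), use $(\sigma,\vartheta)=(F,0)$. $\square$

**7. Random walk on the range of a single family.** To iterate Proposition 6.3(a), we need a comparison function that also covers small values of $m$. Set $\kappa=\lambda^{-2}$, $y_k=K^4+J-k$ and

$$\Phi_k(m)=K^4\big(m^{1-\kappa}+(\lambda K)^{3/4}m^{1/4}\big)(m+y_k)^{-1+2\kappa}.$$

LEMMA 7.1. *Every regular cell $Q$ of level $k$ satisfies $V^+(Q)\le\Phi_k(m(Q))^2$.*

PROOF. Write $m=m(Q)$. Taking $\chi=0$ gives $V^+(Q)\le\min(1,2m)$. This proves the claim if $k=J$, if $m\le t^{-4}$, or if $m\ge t$. For the remaining cases we use downward induction on $k$, noting that

$$\Phi_{k+1}(m)^2\le\Big(1+\frac3{m+K^4}\Big)\Phi_k(m)^2.\tag{7.1}$$

For $g(m)=m^a(m+y)^{-b}$ and $w=m/(m+y)$, we have

$$m^2g''/g=(a-bw)^2-a+bw^2.$$

This is convex in $w$. For the first summand of $\Phi=\Phi_{k+1}$, it equals $-\kappa(1-\kappa)$ at both $w=0$ and $w=1$. For the second summand, it is at most $-1/6$ when $w\le1/10$. When $w>1/10$ it is at most $2$, and the second summand is then less than $1/K$ times the first. Hence $m^2\Phi''/\Phi\le-\kappa/2$ everywhere.

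If $K\le m\le t$, Proposition 6.3(a) applies with $\Delta\le-c\lambda^4/m$. This outweighs both its error term and (7.1).

Now let $t^{-4}\le m\le K$, and put $\sigma=\Phi^2$. On $(0,4K]$ the second summand dominates, so $x^2\sigma''(x)\le-c\sigma(x)$ there. For $0<x\le4K$ it follows that

$$\sigma(x)\le\sigma(m)+\sigma'(m)(x-m)-c\sigma(m)(1-x/m)_+^2.\tag{7.2}$$

Argue as in Proposition 6.3, with $h=0$. By (2.1), $\mathbf E(Y^2;Y>4K)$ is negligible at each site, so $V^+(Q)\le\mathbf E\langle\sigma(Y)\mathbf 1_{\{Y\le4K\}}\rangle_Q$ up to a negligible error. Lemma 6.1 gives $\operatorname{Var}Y\ge cm$, whence $\mathbf E|Y-m|\ge cm/K$. Since $\mathbf EY=(1+O(1/\Lambda))m$, we obtain $\mathbf E(1-Y/m)_+^2\ge cK^{-2}$. Thus (7.2) gives $V^+(Q)\le(1-cK^{-2})\sigma(m)$, which again outweighs (7.1). $\square$

PROPOSITION 7.2. *With probability tending to one, there are functions $u_1,\dots,u_4$ on $S_n$ such that*

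$$|u_i(x)-x_i|\le N/\Lambda,\qquad\mathcal E(u_i)\le\lambda^Cnt^{-2}.$$

PROOF. Work under $\mathbf P$ with one ancestor. On each cell of level $0$ meeting the ball of radius $\lambda N$, add to $x_i$ the minimizer for $\mathcal V^+(Q,e_i)$. Truncating the resulting function within each cell does not increase any gradient, so we may assume that it is within $Cs_0$ of $x_i$. Its energy in the ball is at most

$$Z=\sum_Q|Q|\,\mathcal V^+(Q,e_i).$$

Let $\mathcal A\in\mathcal F_{r_0}$ be the event that the skeleton of scale $r_0$ is not just the ancestor. Its probability is of order $N^{-2}$. We have $\Phi_0(m)^2\le\lambda^Ct^{-2}(1+m^2)$. With $G=G_{tN}$, Jensen's inequality and the second moment formula give

$$\sum_Q|Q|\,\mathbf Em(Q)^2\le\sum_wG(w)\sum_Q|Q|\langle G(w-\cdot)\rangle_Q^2\le C\lambda^4N^2.$$

By Lemma 7.1, regular cells therefore contribute at most $\lambda^Ct^{-2}N^2$ to $\mathbf E(Z;\mathcal A)$. Cells within distance $CN/\Lambda$ of the origin contribute at most $CN^2\Lambda^{-4}$. By Lemma 2.3, the other irregular cells contribute at most $C\lambda^2N^2\Lambda^{-2}$.

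Let $\mathcal A'$ be the event that $\mathcal A$ occurs and the family has at least $n$ members. As $\eta_{r_0}$ is of order $1/n$, we have $\mathbf P(\mathcal A')\ge cN^{-2}$. So $\mathbf E(Z\mid\mathcal A')\le\lambda^Cnt^{-2}$.

Given the embedded tree, the probability of $\mathcal A$ depends only on its size. Under $\mathcal A'$ the tree is thus a mixture of the $T_k$ with $k\ge n$, and by (K3) it contains a copy of $T_n$. By (K2), the range of this copy lies in the ball with probability tending to one. Restrict the functions to it and apply Markov's inequality. $\square$

We can now prove the result for a single family. Let $d_{\rm H}$ denote Euclidean Hausdorff distance.

THEOREM 7.3. *There is a constant $b<\infty$ such that the following hold, where $\lambda=\ln\ln n$.*

(a) *With probability tending to one, for all $B_1,B_2\subseteq S_n$ with $\mu_n(B_i)\ge1/\lambda$ and Euclidean distance at least $n^{1/4}/\lambda$, the effective conductance between them satisfies*

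$$\lambda^{-b}\frac{n^{1/2}}{(\ln n)^2}\le C_{\rm eff}(B_1,B_2)\le\lambda^b\frac{n^{1/2}}{(\ln n)^2}.$$

(b) *Let $X$ be the random walk on $S_n$ started from the origin, and let $\tau_\pm=\lambda^{\pm b}n^{1/2}\ln n$. Then, in probability,*

$$n^{-1/4}\sup_{\tau\le\tau_-}|X_\tau|\to0,\qquad n^{-1/4}d_{\rm H}\big(\{X_\tau:\tau\le\tau_+\},S_n\big)\to0.$$

*The same is true for the discrete time simple random walk.*

PROOF. The lower bound in (a) is immediate from Proposition 5.2. For the upper bound, use the test function $\psi(u_1,\dots,u_4)$. Here $\psi$ is $C\lambda/N$-Lipschitz, and equals $0$ and $1$ within distance $N/(3\lambda)$ of $B_1$ and $B_2$, respectively.

For (b), re-rooting at a uniform particle allows us to start $X$ from $\mu_n$ and measure displacement from $X_0$. Under the uniform measure on $S_n$, the forward–backward martingale decomposition [19] and Doob's inequality give

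$$E\sup_{\tau\le\tau_-}|u_i(X_\tau)-u_i(X_0)|^2\le C\tau_-\frac{\mathcal E(u_i)}{|S_n|}\le\lambda^{C-b}N^2,$$

where we used (K1) and Proposition 7.2. Cover the ball of radius $\lambda N$ by cubes of side $N/\Lambda$. Lemma 5.1 then shows that $\mu_n(H)$ is negligible. Outside $H$, the measure $\mu_n$ is at most $C\lambda^7$ times the uniform measure. The first limit follows for large $b$.

For the second, let $\mu_n(B)\ge1/\lambda$, let $\tau_B$ be the hitting time of $B$, and put $w(x)=E_xe^{-\tau_B/\tau_+}$. This function minimizes $\mathcal E(w)/8+\sum_{S_n}w^2/\tau_+$ among functions equal to one on $B$. Comparison with the constant function gives $\mathcal E(w)\le8|S_n|/\tau_+$. By Proposition 5.2,

$$\mu_n(B)(1-\bar w)\le\int|w-\bar w|\,d\mu_n\le\lambda^{C-b/2}.$$

For large $b$, the walk therefore hits $B$ by time $\tau_+$ with probability tending to one. Apply this to the balls of radius $\varepsilon N$ about the points of an $\varepsilon N$-net of $S_n$. By (K2), their number is tight, and with probability tending to one they all have mass at least $1/\lambda$.

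The jump rates of $X$ lie in $[1/8,1]$, so the discrete time statement follows on increasing $b$. $\square$

**8. Scaling limit for many families.** We finish by identifying the conductivity exactly when $m$ is of order $t$.

PROPOSITION 8.1. *Let $Q$ be a regular cell of level $1$, and let $\varrho=1-e^{-\pi^2m(Q)/t}$. Uniformly for $m(Q)/t$ in compact subsets of $(0,\infty)$,*

$$V^+(Q)\le\varrho^2+o(1),\qquad V^-(Q)\le\varrho^{-2}+o(1),\qquad V^0(Q)\ge\varrho-o(1).$$

PROOF. Let $\theta_k=\frac12\sum_{k\le i<J}v_i$, so that $\theta_1\sim t/\pi^2$ by (6.3). The function $1-e^{-m/\theta}$ is annihilated by $\mathcal D=m\partial_m^2-\partial_\theta$. We perturb it into a supersolution and a subsolution. With $\varepsilon=t^{-1/10}$, set

$$\theta^\pm=\theta\mp\sqrt t,\qquad f_\pm=1-e^{-m/\theta^\pm},$$

$$F_+=f_+^{1-\kappa}+\varepsilon f_+^\kappa,\qquad F_-=\Big(\frac{f_-^{3A+1}}{(f_-+\varepsilon)^{3A}}\Big)^{1+\kappa}\Big(1+\frac m{t^{3/2}}\Big)^{-3A}.$$

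We use $F_-$ at all levels, and $F_+$ at those for which $\theta_k^+\ge t^{1/4}$. Both are admissible functions of $m$.

For any smooth $g$, we have $\mathcal Dg(f_\pm)=m(\partial_mf_\pm)^2g''(f_\pm)$. Also, $m\partial_mf_\pm\ge cf_\pm$ when $m\le\theta^\pm$, and $x^{3A+1}/(x+\varepsilon)^{3A}$ is convex. It follows that

$$\frac{\mathcal DF_+}{F_+}\le-\frac{c\kappa}m\mathbf 1_{\{m\le\theta^+\}},\qquad\frac{\mathcal DF_-}{F_-}\ge\frac{c\kappa}m\mathbf 1_{\{m\le\theta^-\}}-Ct^{-3/2}.\tag{8.1}$$

We claim that regular cells of level $k$ satisfy

$$V^+\le e^{\delta_k^+}F_+^2,\qquad V^-\le e^{\delta_k^-}F_-^{-2},\qquad V^0+t^{-A}\ge e^{-\delta_k^-}F_-,\tag{8.2}$$

with $F_\pm$ evaluated at $(m(Q),\theta_k)$. Here

$$\delta_k^\pm=C\sum_{i>k}\big(\lambda^2/\theta_i^\pm+Tt^{-3/2}\big),$$

the sum being over the levels in use. Successive $\theta_i$ differ by an amount of order $T$, so $\delta_k^\pm=O(\lambda^3/T)=o(1)$. At level $1$ we have $F_\pm=\varrho+o(1)$, so (8.2) implies the proposition.

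We first check the boundary cases. At the levels in use for $F_+$, we have $y_k\ge c\sqrt t/T$. For $m\le t^{1/3}$, this gives

$$\Phi_k(m)\le\lambda^Ct^{-1/6}\min(1,m^{1/4})\le\varepsilon f_+^\kappa,$$

and Lemma 7.1 yields the bound on $V^+$. If $m\ge t^2$, or if $m\ge t^{1/3}$ at the last level in use, then $F_+\ge1$ and the bound is trivial.

If $m\notin[K,t^2]$, then $F_-\le t^{-A}$ and the other two bounds are trivial. At level $J$ a cell is a single site. When $m\ge K$, this site lies in $W_1$ with negligible probability, by (2.1). Since $F_-\le(1+\varepsilon)^{-1}$, the two bounds hold there as well.

For $K\le m\le t^2$, apply Proposition 6.3 to the bounds at level $k+1$, and compare the result with

$$F_\pm(m,\theta_k)=F_\pm(m,\theta_{k+1})\Big\{1+\frac{v_k}2\frac{\partial_\theta F_\pm}{F_\pm}+O\Big(\frac{T^2}{(\theta_{k+1}^\pm)^2}\Big)\Big\}.$$

The discrepancy is a multiple of $v_k\mathcal DF_\pm/F_\pm$, together with the error $C\lambda^2/m$. If $m\le\theta_{k+1}^\pm$, then (8.1) provides a gain of $c\kappa T/m=c\lambda^4/m$, which absorbs that error. Otherwise the error is at most $C\lambda^2/\theta_{k+1}^\pm$. This and the remaining errors are covered by $\delta_k^\pm-\delta_{k+1}^\pm$, which completes the induction. $\square$

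THEOREM 8.2. *Fix $\alpha>0$. Let $S$ be the range of $\lfloor\alpha N^2\ln N\rfloor$ independent critical Poisson branching random walks started at the origin of $\mathbb Z^4$, and set*

$$\rho(y)=1-\exp\Big(-\frac\alpha{2|y|^2}\Big),\qquad\rho(0)=1.$$

*The following statements hold in probability as $N\to\infty$.*

(a) *The measures $m_N=N^{-4}\sum_{x\in S}\delta_{x/N}$ converge vaguely to $\rho(y)\,dy$.*

(b) *Let $X$ start from a uniform point of $S\cap\{|x|\le N\}$. The conditional law of $(N^{-1}X_{N^2\tau})_{\tau\ge0}$ given $S$ converges weakly, for the Skorokhod topology, to the law of the diffusion with generator*

$$\mathcal L=\frac1{8\rho}\operatorname{div}(\rho^2\nabla)$$

*and initial density proportional to $\rho\mathbf 1_{\{|y|\le1\}}$.*

PROOF. Put $n=N^4$. By the labelling construction, a critical family can be coupled to agree with one of mean $\beta_{tN}$ except with probability $(tN)^{-2}$. The total error is $O(1/t)$, so we may work under $\mathbf P$.

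Fix a compact annulus $U\subset\mathbb R^4\setminus\{0\}$. The asymptotics $G_{tN}(x)\sim2/(\pi^2|x|^2)$ on $NU$ give

$$\pi^2M_{tN}(Ny)/t\to\alpha/(2|y|^2)\quad\text{uniformly on }U.$$

By (2.1) and Lemma 2.3, each cell of level $1$ near $Ny$ is regular and has $\varrho=\rho(y)+o(1)$, except with negligible probability. There are at most $e^{CT}$ such cells. So Lemma 4.2, with $r=tN$, shows that with probability tending to one they are all good.

Group the cells into cubic blocks of side about $N/\Lambda$. Lemma 2.4, with $r=r_1$, applies on each block to $\mathbf 1_{W_{s_1}}$ and, after division by a power of $t$, to the variables $\mathcal V^\pm$. Together with Proposition 8.1, it shows that for each smooth vector field $\xi$ supported in $U$,

$$N^{-4}\sum_Q|Q|\,\mathcal V^\pm(Q,\xi_Q)\le\int\rho^{\pm2}|\xi|^2+o(1)\tag{8.3}$$

in probability, where $\xi_Q$ is the value of $\xi(\cdot/N)$ at a site of $Q$.

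In the same way, the density of the complement of $W_{s_1}$ in a given block is at least $\rho-o(1)$ with probability tending to one. This complement is contained in $S$, and by (K1) the expected density of $S$ is $\rho+o(1)$. Therefore

$$\text{both densities are }\rho+o(1)\text{ in }L^1(\mathbf P),\text{ uniformly over blocks.}\tag{8.4}$$

As the density near the origin is at most one, this proves (a).

To prove (b), pass to a subsequence along which the cells are good, (8.3) holds and the average error in (8.4) over blocks vanishes, almost surely. We do this simultaneously for an exhausting sequence of annuli and a countable dense family of fields. The rest of the argument is deterministic. Write $\mathcal E_N=N^{-2}\mathcal E$ and $\mathcal E_\infty(u)=\int\rho^2|\nabla u|^2$.

First let $\psi\in C_c^\infty(\mathbb R^4)$. On each cell outside a small ball about the origin, add to $\psi(\cdot/N)$ the function $\chi/N$, where $\chi$ is the minimizer for $\mathcal V^+(Q,(\nabla\psi)_Q)$, truncated as in Proposition 7.2. Letting the ball shrink slowly and using (8.3), we obtain functions $\psi_N$ with

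$$\|\psi_N-\psi(\cdot/N)\|_\infty\to0,\qquad\limsup\mathcal E_N(\psi_N)\le\mathcal E_\infty(\psi).\tag{8.5}$$

Next, suppose that the $u_N$ are uniformly bounded and that $u_Nm_N\to u\rho\,dy$ vaguely. We claim that

$$\liminf\mathcal E_N(u_N)\ge\mathcal E_\infty(u).\tag{8.6}$$

We may assume that the energies are bounded. Extend $u_N$ to $\tilde u_N$ on $NU$ by Proposition 4.3, and truncate the extension at $\pm\|u_N\|_\infty$. Its lattice energy is at most $Ct^{A_1}N^2$. By the lattice Poincaré inequality, its squared deviations from its block averages sum to $o(N^4)$. Together with (8.4), this shows that $\tilde u_N(N\cdot)\to u$ weakly on $U$.

For $\xi$ supported in the interior of $U$, let $j_N$ be $\xi(\cdot/N)$ plus the minimizers for $\mathcal V^-(Q,\xi_Q)$. These minimizers are solenoidal, so

$$N^{-3}(j_N,\nabla\tilde u_N)\to-\int u\operatorname{div}\xi.$$

Since $A=A_1+1$, Proposition 4.3 also gives

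$$\sum_{NU}\frac{|\nabla\tilde u_N|^2}{1+t^A\mathbf 1_{W_{s_1}}}\le(1+t^{-1})\,\mathcal E(u_N).$$

The Cauchy–Schwarz inequality and (8.3) now yield

$$\Big(\int u\operatorname{div}\xi\Big)^2\le\Big(\int\rho^{-2}|\xi|^2\Big)\liminf\mathcal E_N(u_N).$$

Taking the supremum over $\xi$ proves (8.6), because a point is removable for the Sobolev space $H^1$ in dimension four.

Fix $z>0$ and $g\in C_c(\mathbb R^4)$. The resolvent of the rescaled walk applied to $g$ is bounded by $\|g\|_\infty/z$. It is the minimizer $u_N$ of

$$I_N(u)=\tfrac18\mathcal E_N(u)+\int(zu^2-2gu)\,dm_N.$$

Define $I$ in the same way from $\mathcal E_\infty$ and $\rho\,dy$. By (8.6), $\liminf I_N(u_N)\ge\min I$. Hence, by (8.5),

$$\limsup\Big\{\tfrac18\mathcal E_N(u_N-\psi_N)+z\int(u_N-\psi_N)^2dm_N\Big\}\le I(\psi)-\min I.\tag{8.7}$$

Cutting off and mollifying the minimizer of $I$ makes the right-hand side arbitrarily small. So the resolvents converge strongly to those of $\mathcal L$. Strong convergence of resolvents on a convergent sequence of Hilbert spaces implies that of the semigroups ([12], Theorem 2.4). The finite-dimensional distributions therefore converge.

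For tightness, take $z=1$ and $g=\psi-\mathcal L\psi$, so that the right-hand side of (8.7) is zero. The initial law has bounded density with respect to $m_N$. The maximal inequality for reversible processes [11] then shows that $(u_N-\psi_N)(X_{N^2\tau})\to0$ in probability, locally uniformly in $\tau$. The rescaled generator applied to $u_N$ is $u_N-g$, which is uniformly bounded.

Thus each smooth test function of the rescaled walk is approximated by a bounded semimartingale with bounded drift. This gives tightness in the one-point compactification of $\mathbb R^4$ ([8], Theorems 3.9.1 and 3.9.4). The coefficients of $\mathcal L$ are smooth and bounded, so the limit does not explode, and the proof is complete. $\square$
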